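# Optimal universal graphs for planar graphs and all minor-closed classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a graph with exactly $n$ vertices and $O(n\log n)$ edges that contains every $n$-vertex planar graph. This matches the classical lower bound and settles, up to a constant factor, a problem going back to Babai, Chung, Erdős, Graham and Spencer (1982). The same bound holds for every proper minor-closed class. We also obtain adjacency labels of $\log_2 n+O(\log\log n)$ bits for every such class.

## 1. Introduction

For a graph class $\mathcal C$, let $u_{\mathcal C}(n)$ be the least number of edges in a graph that contains every $n$-vertex member of $\mathcal C$ as a subgraph. Suppose $\mathcal C$ contains all star forests. Then the $i$-th largest degree of such a host graph is at least $\lfloor n/i\rfloor-1$, so
$$u_{\mathcal C}(n)=\Omega(n\log n).\tag{1}$$

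### Previous results

The bound (1) is known to be tight for trees [7, 10] and for graphs of bounded treewidth [3, 11]. For planar graphs, and for proper minor-closed classes in general, the known upper bounds are as follows.

| Source | Planar | Minor-closed |
|---|---|---|
| Babai et al. [2], 1982, via separators | $O(n^{3/2})$ | $O(n^{3/2})$ |
| Esperet, Joret and Morin [9], 2023 | $n\,2^{O(\sqrt{\log n\log\log n})}$ | |
| Dujmović et al. [8], November 2026 | $n\,2^{O(\sqrt{\log n})}$ | $n^{1+o(1)}$ |
| **This paper** | $O(n\log n)$ | $O(n\log n)$ |

The hosts in [8, 9] have more than $n$ vertices. For planar graphs of bounded degree, Capalbo [6] showed that $O(n)$ edges suffice.

For containment as an *induced* subgraph, Rotbart [19] recently obtained hosts with $n(\log n)^{O(1)}$ vertices for planar and apex-minor-free graphs. For general minor-closed classes his bound is $n\,2^{O(\sqrt{\log n\log\log n})}$ vertices.

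### New results

**Theorem 1.** For all $h\ge3$ and $n\ge2$ there is a graph with exactly $n$ vertices and $O(h^{10}n\log n)$ edges that contains every $n$-vertex $K_h$-minor-free graph as a spanning subgraph.

The case $h=5$ shows that the answer for planar graphs is $\Theta(n\log n)$. More generally, star forests are the only reason for a superlinear bound.

**Theorem 2.** Let $\mathcal C$ be a proper minor-closed class. If $\mathcal C$ contains all star forests, then $u_{\mathcal C}(n)=\Theta(n\log n)$. Otherwise $u_{\mathcal C}(n)=O(n)$. Both upper bounds are attained on exactly $n$ vertices.

**Theorem 3.** Fix $h\ge 3$ and $k\ge 1$. There is a graph with $O(n\log^k n)$ vertices and $O(n\log^{2k}n)$ edges that contains, as an induced subgraph, every $n$-vertex $K_h$-minor-free graph having an orientation with out-degrees at most $k$. Consequently, every proper minor-closed class has adjacency labels of $\log_2n+O(\log\log n)$ bits.

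### The idea

We start from the interval construction of Frati, Hoffmann and Tóth [10], which builds on Chung and Graham [7]. In its simplest form, used in [10] for caterpillars, the vertices are arranged in sequence and receive the radii $1,3,1,7,1,3,1,15,\dots$. Each vertex is joined to everything within its radius. Every interval then contains a vertex adjacent to the whole interval, and each scale costs $O(n)$ edges.

Our host is this construction in three dimensions, with cubes in place of intervals. To embed a graph, we start with all its vertices at one point and spread them out one scale at a time.

At scale $r$, each vertex $v$ carries a ball of radius $r\,a(v)$, and adjacent vertices have intersecting balls. We keep $\sum a(v)^2$ bounded in every cube of side $r$. Dividing $r$ by $b$ multiplies this sum by $O(b^2)$, but lets us distribute it among $b^3$ subcubes. This gain is the reason for using three dimensions. In each cube only boundedly many vertices have $a(v)>1$, and these go to the host vertices of radius about $r$.

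## 2. Preliminaries

Until Section 7.2, all implicit constants are absolute. Besides Hall's theorem and the Lovász local lemma, we use two published results.

**Theorem A** (Bollobás and Thomason [5]; Komlós and Szemerédi [14]). There is a constant $c$ such that every graph of average degree at least $cp^2$ contains a subdivision of $K_p$.

**Theorem B** (Abraham et al. [1], improving [13]). There is $\beta=O(h)$ with the following property. For every $\Delta>0$, every $K_h$-minor-free graph with positive edge lengths has a random vertex partition such that:

- every part has diameter at most $\Delta$ in the shortest-path metric of the whole graph;
- each ball of radius $\tau$ lies in a single part with probability at least $1-\beta\tau/\Delta$.

Let $\mathbb T=(\mathbb R/\mathbb Z)^3$. We use the sup-norm throughout and write $d$ for the resulting distance on any torus.

When $1/r$ is a positive integer, the **$r$-cells** are the half-open cubes of side $r$ in the standard grid on $\mathbb T$. Two cells are **neighbours** if their closures meet. A cell has at most 27 neighbours, counting itself. If $S$ is a union of $r$-cells, $S^+$ denotes the union of their neighbours.

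Let $|V|=n$. A map $x:V\to\mathbb T$ is **$r$-balanced** if
$$|x^{-1}(S)|\le n\operatorname{vol}(S^+)\qquad\text{for every union $S$ of $r$-cells.}$$

**Lemma 4.** If $x$ is $r$-balanced, then $\mathbb T$ has a partition into sets $A_v$ ($v\in V$) of volume $1/n$ such that every point of $A_v$ is within $2r$ of $x(v)$.

*Proof.* Give each vertex supply $1/n$ and each cell capacity $r^3$. Allow $v$ to send its supply to the neighbours of the cell containing $x(v)$. Balance gives Hall's condition for this transportation problem. Total supply equals total capacity, so every cell is filled. Slice each cell according to the amounts it receives. ∎

## 3. Soft separators

The next lemma is the only place where the excluded minor is used in proving Theorem 1.

Its proof adapts the flow–metric duality of Biswal, Lee and Rao [4] and of Kelner, Lee, Price and Teng [12]. The passage from paths to a minor follows Korhonen and Lokshtanov [15]. Using distances to cluster boundaries, later multiplied by random coefficients, follows Rao [18].

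**Lemma 5.** Let $0<\varepsilon<1$. Let $H$ be $K_h$-minor-free, with vertex weights $0<w(v)<\varepsilon$ of total at most 1. There are a partition $\mathcal P$ of $V(H)$ and functions $\varphi:V(H)\to[0,1]$ and $g:V(H)\to[0,\infty)$ such that:

- **(a)** every part, and also the set $\{v:\varphi(v)<1\}$, has weight at most $\varepsilon$;
- **(b)** for an edge $uv$ inside a part, $|\varphi(u)-\varphi(v)|\le g(u)+g(v)$, and for an edge $uv$ between parts, $\max\{\varphi(u),\varphi(v)\}\le g(u)+g(v)$;
- **(c)** $\sum_v g(v)^2\le B$, where $B=B(h,\varepsilon)=O(h^{10}\varepsilon^{-4})$.

*Proof.* By adding isolated vertices, assume that the total weight is 1.

A *routing* is a probability distribution $p$ on paths of $H$ such that the paths from $u$ to $v$ have total probability at most $w(u)w(v)/\varepsilon^2$, for all $u,v$. Here paths have ordered ends and may consist of one vertex. Let $c_p(v)$ be the probability that the path contains $v$. With $c$ from Theorem A, put
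$$t=\lceil 2ch^4/\varepsilon^2\rceil+1,\qquad m=\varepsilon^2\binom t2=O(h^8\varepsilon^{-2}).$$

*Step 1: every routing satisfies $\|c_p\|_2^2>1/m$.*

Suppose not. Sample $z_1,\dots,z_t$ independently from $w$. Then, independently for each $i<j$, choose at most one path $\gamma_{ij}$ from $z_i$ to $z_j$, taking each such path $\gamma$ with probability
$$\varepsilon^2p(\gamma)/\bigl(w(z_i)w(z_j)\bigr).$$
These probabilities sum to at most 1.

Unconditionally, $\gamma_{ij}=\gamma$ with probability $\varepsilon^2p(\gamma)$, and the choices for disjoint index pairs are independent. The expected number of chosen paths is $m$. A *conflict* consists of two disjoint index pairs whose paths meet. The expected number of conflicts is at most $\frac12m^2\|c_p\|_2^2\le m/2$.

Delete one path from each conflict. For some outcome this leaves a graph $\Gamma$ on $\{1,\dots,t\}$ with at least $m/2$ edges, in which disjoint edges correspond to disjoint paths of $H$. Its average degree is at least $m/t\ge ch^4$, so it contains a subdivision of $K_{h^2}$. Subdividing every edge of $K_h$ twice gives a graph on $h^2$ vertices. Hence $\Gamma$ contains a subdivision of $K_h$ in which every subdividing path has at least three edges.

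For a branch vertex $i$, let $C_i$ be the union of the paths $\gamma_e$ over the edges $e$ of this subdivision at $i$. For branch vertices $i\ne j$, let $L_{ij}$ be the union of the $\gamma_e$ over the edges of the subdividing path from $i$ to $j$, omitting its first and last edges.

The $C_i$ are connected and pairwise disjoint. Each $L_{ij}$ is connected, meets $C_i$ and $C_j$, and avoids all other sets of either kind. Choosing a $C_i$–$C_j$ path in each $L_{ij}$ gives a $K_h$ minor, a contradiction.

*Step 2: a metric in which heavy sets have large diameter.*

If routings exist, the vectors $c_p$ form a compact convex set. Let $c_*$ be its point of least Euclidean norm, so that $\langle c_*,c_p\rangle\ge\|c_*\|_2^2$ for all $p$. Put $\ell=c_*/\|c_*\|_2^2$. If no routing exists, put $\ell=0$. In both cases
$$\|\ell\|_2^2<m,\qquad \langle\ell,c_p\rangle\ge1\ \text{ for every routing }p.$$
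Increase $\ell$ slightly to make it positive while keeping these properties. Give each edge $uv$ length $\ell(u)+\ell(v)$.

We claim that every set $S$ with $w(S)\ge\varepsilon$ has diameter at least 1. Note that $|S|\ge2$. We may assume that $S$ lies in one component. Choose two vertices of $S$ independently with probabilities proportional to $w$, and join them by a shortest path. This is a routing, so one of these shortest paths $\gamma$ has $\sum_{v\in\gamma}\ell(v)\ge1$. If $\gamma$ has an edge, its length is at least 1. If it is a single vertex, that vertex is at distance at least 1 from every other vertex. The claim follows.

*Step 3: the partition.*

Apply Theorem B to each component with $\Delta=1/2$ and $\tau=\varepsilon/(2\beta)$. By Step 2, all parts have weight less than $\varepsilon$. Writing $P(v)$ for the part containing $v$, set
$$\varphi(v)=\min\{1,\operatorname{dist}(v,V(H)\setminus P(v))/\tau\},\qquad g=\ell/\tau .$$
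Each $v$ has $\varphi(v)<1$ with probability at most $\varepsilon$, so some outcome satisfies (a). Property (b) follows from the definition of $\varphi$ and the triangle inequality. Finally, $\|g\|_2^2\le m/\tau^2$ gives (c). ∎

## 4. Exact smoothing

We next turn a balanced map into an exactly uniform distribution by a Lipschitz random perturbation. The proof uses Moser's flow method [17]. Let $\mathbb U=(\mathbb R/\mathbb Z)^9$.

**Lemma 6.** There is an absolute constant $C_0\ge1$ such that, for every $r$-balanced $x:V\to\mathbb T$, there is a map $F:\mathbb T\times\mathbb U\to\mathbb T$ with the following properties. Write $p_y$ for the distribution of $F(y,U)$ when $U$ is uniform on $\mathbb U$.

- **(a)** $d(F(y,u),y)\le8r$.
- **(b)** $d(F(y,u),F(y',u'))\le C_0\bigl(d(y,y')+r\,d(u,u')\bigr)$.
- **(c)** $p_y(S)\le C_0r^{-3}\operatorname{vol}(S)$ for every $y$ and every measurable $S$.
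- **(d)** $\sum_{v\in V}p_{x(v)}(S)=n\operatorname{vol}(S)$ for every measurable $S$.

*Proof.* The function $\sigma(s)=8r\operatorname{dist}(s,\mathbb Z)-2r$ maps a uniform point of $\mathbb R/\mathbb Z$ to a uniform point of $[-2r,2r]$. Define $\xi:\mathbb U\to\mathbb R^3$ by
$$\xi_i(u)=\sigma(u_{3i-2})+\sigma(u_{3i-1})+\sigma(u_{3i})\qquad(i=1,2,3).$$
Then $|\xi|\le6r$, and $\xi$ is $24r$-Lipschitz.

A sum of three independent uniform variables has a $C^1$ density that is positive in the interior of its support. Since $r\le1$, the density $\kappa$ of $\xi(U)\bmod 1$ on $\mathbb T$ is therefore $C^1$ and satisfies:

- $\kappa=O(r^{-3})$ and $|\nabla\kappa|=O(r^{-4})$;
- $\kappa(y)=0$ when $d(y,0)>6r$;
- $\kappa(y)=\Omega(r^{-3})$ when $d(y,0)\le3r$.

Take the sets $A_v$ of Lemma 4. For $z\in A_v$, choose $\delta(z)\in[-2r,2r]^3$ measurably with $z=x(v)+\delta(z)$. For $0\le t\le1$, put $z_t=z-(1-t)\delta(z)$ and
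$$f_t(y)=\int_{\mathbb T}\kappa(y-z_t)\,dz,\qquad I_t(y)=\int_{\mathbb T}\delta(z)\,\kappa(y-z_t)\,dz .$$
Then
$$f_0(y)=\frac1n\sum_v\kappa(y-x(v)),\qquad f_1=1,\qquad \partial_tf_t+\operatorname{div}I_t=0 .$$

Only points $z$ within $8r$ of $y$ contribute to these integrals. Every $z$ within $r$ of $y$ has $\kappa(y-z_t)=\Omega(r^{-3})$. Hence
$$f_t=\Theta(1),\qquad |\nabla f_t|=O(1/r),\qquad |I_t|\le2rf_t,\qquad \|DI_t\|=O(1).$$
So $X_t=I_t/f_t$ is a $C^1$ vector field with $|X_t|\le2r$ and $\|DX_t\|=O(1)$.

Let $\Phi_t$ be its flow, with $\Phi_0$ the identity, and put $\Phi=\Phi_1$. The diffeomorphism $\Phi$ moves points by at most $2r$. It is $O(1)$-Lipschitz by Grönwall's inequality. By Liouville's formula,
$$\frac{d}{dt}\bigl[f_t(\Phi_t(y))\det D\Phi_t(y)\bigr]=\bigl(\partial_tf_t+\operatorname{div}(f_tX_t)\bigr)(\Phi_t(y))\,\det D\Phi_t(y)=0 .$$
Thus $\det D\Phi=f_0$, and so
$$\int_{\Phi^{-1}(S)}f_0=\operatorname{vol}(S).\tag{2}$$

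Define $F(y,u)=\Phi(y+\xi(u))$. Properties (a) and (b) follow from the bounds on $\xi$ and $\Phi$. Moreover,
$$p_y(S)=\int_{\Phi^{-1}(S)}\kappa(z-y)\,dz .$$
Since $\kappa(z-y)\le O(r^{-3})f_0(z)$, equation (2) gives (c). Summing over $y=x(v)$ and using (2) gives (d). ∎

## 5. Passing to the next scale

Let $H$ be a graph on $W\subseteq V$, and let $x:V\to\mathbb T$. An **$(r,\Lambda)$-radius function** for $(H,x)$ is a function $a:W\to[0,\infty)$ such that:

- **(R1)** $d(x(u),x(v))\le r\,(a(u)+a(v))$ for every edge $uv$ of $H$;
- **(R2)** $\sum_{v\in W:\,x(v)\in Q}a(v)^2\le\Lambda$ for every $r$-cell $Q$.

**Lemma 7.** There are absolute constants $b$ and $\varepsilon$, with $b\ge2$ an even integer and $0<\varepsilon\le b^{-3}$, and for each $h$ a number $\Lambda=O(h^{10})$ with $\Lambda\ge1/\varepsilon$, for which the following holds. Suppose that:

- $nr^3\ge2\Lambda/\varepsilon$, and $x:V\to\mathbb T$ is $r$-balanced;
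- $H$ is a $K_h$-minor-free graph on $W\subseteq V$;
- $(H,x)$ has an $(r,\Lambda)$-radius function $a$ with $a\le1$;
- $x$ maps at most $2\Lambda$ vertices of $V\setminus W$ to each $r$-cell;
- for each $v\notin W$, a point $x'(v)$ within $r$ of $x(v)$ is prescribed.

Then $x'$ extends to an $(r/b)$-balanced map on $V$ with $d(x(v),x'(v))\le8r$ for all $v$, such that $(H,x')$ has an $(r/b,\Lambda/2)$-radius function $a'\ge2a$.

*Proof.* We fix the constants in the following order.

1. Put $L=17^3$, $C_1=55C_0$ and $C_2=L(C_0+1)$.
2. Choose an even $b\ge8C_1^2C_2$, and put $\eta=L^{-2}b^{-6}$.
3. Choose $\varepsilon\le b^{-3}$ small enough for Step 3 below. This depends only on $b$.
4. With $B=B(h,\varepsilon)$ from Lemma 5, put $\Lambda=\max\{1/\varepsilon,\ 8\cdot27^2C_1^2b^2LB\}$.

Below, $Q$ denotes an $r$-cell and $q$ an $(r/b)$-cell, which we call a *small cell*. Put $M=nr^3$ and $V_Q=x^{-1}(Q)$. Balance gives $|V_Q|\le27M$.

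*Step 1: the random map.*

Set $a=0$ outside $W$, and define
$$w_1(v)=1/M,\qquad w_2(v)=a(v)^2/\Lambda,\qquad w=(w_1+w_2)/756 .$$
Thus $w_1(V_Q)\le27$ and $w_2(V_Q)\le1$. Let $H_Q$ be the subgraph of $H$ induced by the vertices mapped into $Q^+$. Its total $w$-weight is at most $27\cdot28/756=1$, and each of its vertices has weight less than $\varepsilon$. Apply Lemma 5 to $H_Q$ to obtain $\mathcal P_Q,\varphi_Q,g_Q$.

For every $Q$ and every $P\in\mathcal P_Q$, choose an independent uniform vector $Y_{Q,P}\in[0,1]^9$. Put $\psi_Q(v)=\varphi_Q(v)Y_{Q,P}$ for $v\in P$. Extend $\psi_Q$ and $g_Q$ by zero outside $H_Q$. Let
$$\theta_Q(v)=\max\{0,\ 1-d(x(v),Q)/r\}.$$
This equals 1 when $x(v)\in Q$, and 0 when $x(v)\notin Q^+$. With $F$ from Lemma 6, define for $v\in W$
$$U(v)=\sum_Q\theta_Q(v)\psi_Q(v)\bmod1,\qquad x'(v)=F(x(v),U(v)).$$
Every vertex moves by at most $8r$.

*Step 2: edge lengths.*

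For every edge $uv$ of $H$ and every $Q$,
$$|\theta_Q(u)\psi_Q(u)-\theta_Q(v)\psi_Q(v)|\le a(u)+a(v)+g_Q(u)+g_Q(v).\tag{3}$$
Indeed, (R1) gives $|\theta_Q(u)-\theta_Q(v)|\le a(u)+a(v)$. If both ends lie in $H_Q$, then Lemma 5(b) gives $|\psi_Q(u)-\psi_Q(v)|\le g_Q(u)+g_Q(v)$, and (3) follows. If, say, $v$ lies outside $H_Q$, then $\theta_Q(v)=0$, and the left side is at most $\theta_Q(u)\le a(u)+a(v)$.

The left side of (3) is nonzero for at most 54 cells. Put $g=\sum_Qg_Q$. Summing (3) and using Lemma 6(b), we get
$$d(x'(u),x'(v))\le C_1r\,\bigl(a(u)+g(u)+a(v)+g(v)\bigr).$$
So $a'=C_1b\,(a+g)$ satisfies (R1) at scale $r/b$ for every outcome, and $a'\ge2a$. On $V_Q$, only the functions $g_{Q'}$ with $Q'$ a neighbour of $Q$ can be nonzero. By Cauchy–Schwarz,
$$\sum_{v\in V_Q}g(v)^2\le27^2B.\tag{4}$$

*Step 3: choosing the outcome.*

Let $R(Q)$ be the box obtained from $Q$ by taking neighbours eight times. For $v\in V_Q$, it contains $x'(v)$ and has full $p_{x(v)}$-measure. Each box contains at most $Lb^3$ small cells, and each small cell lies in at most $L$ boxes $R(Q)$. For $q\subseteq R(Q)$ and $i\in\{1,2\}$, define
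$$e_i(Q,q)=\sum_{v\in V_Q}w_i(v)\bigl(\mathbf 1[x'(v)\in q]-p_{x(v)}(q)\bigr).$$
We claim that some outcome satisfies
$$|e_i(Q,q)|\le\eta\qquad\text{for all }i,Q,q.\tag{5}$$

Fix $i,Q,q$. Call $v\in V_Q$ *good* if $v\in W$ and $\varphi_Q(v)=1$. By Lemma 5(a), the other vertices of $V_Q$ have total $w_i$-weight at most $756\varepsilon+2\Lambda/M\le757\varepsilon$. For small $\varepsilon$, they contribute at most $\eta/2$ in absolute value.

Condition on all $Y_{Q',P}$ with $Q'\ne Q$. For a good vertex $v$ in a part $P\in\mathcal P_Q$, the point $U(v)$ is a fixed translate of $Y_{Q,P}$ modulo 1. It is therefore uniform on $\mathbb U$.

The good vertices thus contribute a sum of independent mean-zero terms, one for each part $P$. The term for $P$ has absolute value at most $w_i(P\cap V_Q)\le756\varepsilon$, so the variance of the sum is at most $27\cdot756\varepsilon$.

By Chebyshev's inequality and a union bound over $i$ and $q$, the event that (5) fails at $Q$ has probability $O(\varepsilon b^3\eta^{-2})$. For small $\varepsilon$ this is at most $1/500$.

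This event depends only on the variables $Y_{Q',P}$ with $Q'$ a neighbour of $Q$. It therefore shares variables with at most $5^3-1=124$ other such events. Since $4\cdot124/500<1$, the local lemma gives (5). Fix such an outcome.

*Step 4: balance.*

Let $S$ be a union of small cells. Take $S^+$ at scale $r/b$, and let $s$ be the number of small cells in $S^+\setminus S$. By Lemma 6(d),
$$|x'^{-1}(S)|-n\operatorname{vol}(S)=M\sum_Q\ \sum_{q\subseteq S\cap R(Q)}e_1(Q,q).$$
The inner sum is zero if $R(Q)$ is contained in $S$ or disjoint from $S$. Otherwise $R(Q)$ contains a small cell of $S^+\setminus S$, because its small cells are connected under the neighbour relation. So at most $Ls$ inner sums are nonzero. By (5), the right side is at most
$$M\cdot Ls\cdot Lb^3\eta=sM/b^3=n\operatorname{vol}(S^+\setminus S).$$
Hence $x'$ is $(r/b)$-balanced.

*Step 5: the sum of squares.*

Fix a small cell $q$. Vertices arrive in $q$ from at most $L$ cells $Q$. By (5) and Lemma 6(c),
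$$\sum_{x'(v)\in q}a(v)^2\le\Lambda L\,(C_0b^{-3}+\eta)\le C_2\Lambda b^{-3}.$$
Together with (4), this gives
$$\sum_{v\in W:\,x'(v)\in q}a'(v)^2\le2C_1^2b^2\bigl(C_2\Lambda b^{-3}+27^2LB\bigr)\le\frac\Lambda4+\frac\Lambda4 .$$
This is (R2) with bound $\Lambda/2$. ∎

## 6. The layout

Keep $b,\varepsilon,\Lambda$ from Lemma 7. If $n<2\Lambda/\varepsilon$, the complete graph proves Theorem 1, so assume $n\ge2\Lambda/\varepsilon$.

Put $r_j=b^{-j}$. Let $J$ be the least integer with $nr_J^3<2\Lambda/\varepsilon$, and put $\rho=r_J$. Then
$$1\le n\rho^3=O(h^{10}),\qquad 1\le J=O(\log n).\tag{6}$$

A **$k$-arc system** of a graph $G$ is a set of arcs $v\to u$, each along an edge of $G$, with at most $k$ arcs leaving each vertex. An edge may carry zero, one or two arcs. For Theorem 1 the empty system suffices.

**Proposition 8.** For every $k\ge1$ there is an integer $D=D(k)\ge0$ with the following property. Let $G$ be a $K_h$-minor-free graph on $V$, with $|V|=n$ and a $k$-arc system. Then there are a $\rho$-balanced map $x:V\to\mathbb T$ and levels $\lambda:V\to\{0,\dots,J\}$ such that:

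- **(i)** if $\lambda(v)=j<J$, then $x(v)$ is the centre of an $r_j$-cell;
- **(ii)** for every edge $uv$, $d(x(u),x(v))\le34b\,r_j$, where $j=\min\{\lambda(u),\lambda(v)\}$;
- **(iii)** for every arc $v\to u$, $\lambda(u)\le\lambda(v)+D$.

*Proof.* We construct sets $V=W_0\supseteq\dots\supseteq W_J$, $r_j$-balanced maps $x_j:V\to\mathbb T$, and $(r_j,\Lambda)$-radius functions $a_j$ for $(G[W_j],x_j)$. Start with $x_0\equiv0$ and $a_0\equiv0$.

In step $j$, every vertex will move by at most $8r_j$, and $a_j\le1$ will hold on $W_{j+1}$. Together with (R1) at the previous step, this ensures that
$$d(x_j(u),x_j(v))\le18b\,r_j\qquad\text{for every edge $uv$ of }G[W_j].\tag{7}$$

For $j<J$, let
$$Z_j=\{v\in W_j:a_j(v)>1\},\qquad W_{j+1}=W_j\setminus Z_j .$$
Each $v\in Z_j$ receives level $j$. In this step it moves to the centre of its $r_j$-cell, and it stays there from then on. By (R2), each $r_j$-cell contains at most $\Lambda$ vertices of $Z_j$.

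Since $b$ is even, the centre of an $r_i$-cell is a corner of the $r_j$-grid whenever $i<j$. So centres at different scales are distinct, and each half-open $r_j$-cell contains at most one centre from all earlier scales together. Hence $x_j$ maps at most $2\Lambda$ vertices of $V\setminus W_{j+1}$ to each $r_j$-cell.

Apply Lemma 7 to $G[W_{j+1}]$ to obtain $x_{j+1}$ and $a'$.

Let $N_j$ be the set of vertices of $W_{j+1}$ that receive an arc from $Z_j$. If such a vertex lands in a given $r_{j+1}$-cell, then by (7) the tail of that arc was within $(18b+8)r_j$ of this cell. So each $r_{j+1}$-cell receives at most $C_3k\Lambda$ vertices of $N_j$, for an absolute constant $C_3\ge1$.

Put $\zeta=(2C_3k)^{-1/2}$. Define $a_{j+1}=\max\{a',\zeta\}$ on $N_j$, and $a_{j+1}=a'$ elsewhere. This adds at most $\Lambda/2$ to each sum in (R2), so $a_{j+1}$ is an $(r_{j+1},\Lambda)$-radius function. This completes step $j$.

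Finally, give level $J$ to the vertices of $W_J$, and put $x=x_J$.

Property (i) holds by construction. From time $j$ onwards, each vertex moves at most $\sum_{i\ge j}8r_i\le16r_j$ in total. Together with (7) and $18b+32\le34b$, this gives (ii).

For (iii), let $v\to u$ be an arc with $\lambda(u)>\lambda(v)=j$. Then $u\in N_j$, so $a_{j+1}(u)\ge\zeta$. This value at least doubles in each step until $u$ receives its level. Hence $D=2+\lceil\log_2(1/\zeta)\rceil$ works. ∎

## 7. The universal graphs

### 7.1 Proof of Theorem 1

List the $\rho$-cells so that consecutive cells are neighbours. Sweep through the list, cutting off volume $1/n$ at a time. This partitions $\mathbb T$ into $n$ **tiles**. By (6), each tile lies within two consecutive cells, so it has diameter at most $2\rho$. Comparing volumes gives:
$$\text{for $R\ge\rho$, only $O(nR^3)$ tiles come within distance $R$ of a given point or tile.}\tag{8}$$

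For $j<J$, let $\mathcal T_j$ be the set of tiles that come within $2\rho$ of the centre of an $r_j$-cell. Let $\mathcal T_J$ be the set of all tiles. By (8),
$$|\mathcal T_j|=O(n\rho^3r_j^{-3})\qquad(0\le j\le J).\tag{9}$$

**The host.** Its vertices are the $n$ tiles. For each $j$, join every tile of $\mathcal T_j$ to all other tiles within distance $36b\,r_j$.

By (8) and (9), each $j$ contributes $O(n\cdot n\rho^3)$ edges. By (6), the total is $O(h^{10}n\log n)$.

**The embedding.** Given $G$, take $x$ and $\lambda$ from Proposition 8, and the sets $A_v$ from Lemma 4 at scale $\rho$. The sets $A_v$ and the tiles are two partitions of $\mathbb T$ into sets of volume $1/n$. By Hall's theorem, there is a bijection $\pi$ from $V$ to the tiles such that $\pi(v)$ meets $A_v$.

The tile $\pi(v)$ comes within $2\rho$ of $x(v)$, so (i) gives $\pi(v)\in\mathcal T_{\lambda(v)}$. For an edge $uv$ with $j=\min\{\lambda(u),\lambda(v)\}$, property (ii) gives
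$$d(\pi(u),\pi(v))\le34b\,r_j+4\rho\le36b\,r_j.\tag{10}$$
One of these two tiles lies in $\mathcal T_j$, so they are adjacent in the host. ∎

### 7.2 Proof of Theorem 3

From here on, implicit constants may depend on $h$ and $k$, and we may assume that $n$ is large.

For a tile $t$, let $\mathcal N_i(t)$ be the set of tiles of $\mathcal T_i$ within distance $36b^{D+1}r_i$ of $t$. Only $O(1)$ centres of $r_i$-cells lie within distance $O(r_i)$ of $t$, so (6) and (8) give $|\mathcal N_i(t)|=O(1)$. Hence $\mathcal N(t)=\bigcup_i\mathcal N_i(t)$ has size $O(\log n)$.

For any $k$-arc system, (iii) and (10) give
$$\pi(u)\in\mathcal N_{\lambda(u)}(\pi(v))\qquad\text{for every arc }v\to u.\tag{11}$$

Define a graph whose vertices are the pairs $(t,S)$, where $t$ is a tile, $S\subseteq\mathcal N(t)$ and $|S|\le k$. Join distinct pairs $(t,S)$ and $(t',S')$ if $t'\in S$ or $t\in S'$. There are $O(\log^kn)$ pairs for each tile. So this graph has $O(n\log^kn)$ vertices and $O(n\log^{2k}n)$ edges.

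Given $G$, use its orientation as the arc system, and map
$$v\longmapsto\bigl(\pi(v),\ \{\pi(u):v\to u\}\bigr).$$
By (11), this map is well defined. Since $\pi$ is injective, two images are adjacent exactly when the two vertices are joined by an arc. Thus the map is an induced embedding.

A proper minor-closed class excludes some $K_h$ as a minor. By Mader's theorem [16] it has bounded degeneracy, so one value of $k$ serves the whole class. Pad $G$ with isolated vertices until its order is a power of two. Label each vertex by the exponent of that power and the index of its image. The labels determine adjacency and have $\log_2n+O(\log\log n)$ bits. ∎

### 7.3 Proof of Theorem 2

If $\mathcal C$ contains all star forests, combine (1) with Theorem 1.

Next consider $K_h$-minor-free graphs of maximum degree at most $k$; for planar graphs, a linear bound in this case is due to Capalbo [6]. Use the arc system containing both directions of every edge. By (iii), the levels of adjacent vertices differ by at most $D$.

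By (11), it therefore suffices to join each $t\in\mathcal T_j$ to the other tiles of $\mathcal N_i(t)$, for all $i$ with $|i-j|\le D$. By (9), this host has $O(\sum_j|\mathcal T_j|)=O(n)$ edges.

Finally, suppose $\mathcal C$ omits a star forest. Then for some $s$, no member of $\mathcal C$ contains $s$ disjoint copies of $K_{1,s}$. A graph with $s$ vertices of degree at least $s(s+1)$ contains such copies, by greedy choice. So deleting the $s$ vertices of largest degree from a member of $\mathcal C$ leaves maximum degree below $s(s+1)$.

Take the bounded-degree host on $n-s$ vertices and add $s$ vertices adjacent to everything. The result has $n$ vertices and $O(n)$ edges, and it contains every $n$-vertex member of $\mathcal C$. ∎

## 8. Remarks

We have not optimised the absolute constants, which are very large, or the exponent of $h$. Theorem 3 does not settle whether planar graphs have adjacency labels of $\log_2n+O(1)$ bits, a question recorded as open in [19].
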